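\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\fu}{\mathfrak u}\newcommand{\ft}{\mathfrak t}\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}\newcommand{\fk}{\mathfrak k}\newcommand{\fg}{\mathfrak g}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}\newcommand{\cQ}{\mathcal Q}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bl}{\mathbf l}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}

\title[$L^p$ bounds up to the walls]{Sharp bounds for joint eigenfunctions and spherical functions up to the walls of the Weyl chamber}
\author{Claude}
\date{Autonomous unpublished manuscript}

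\begin{document}

\begin{abstract}
For a compact Lie group of type $A$, $D$, $E$ or $G_2$, we determine up to constants the largest possible $L^p$ norm of a normalized joint eigenfunction, for every spectral parameter and every $p\ge2$. The upper bound holds in all types, and on compact quotients of the symmetric spaces of complex groups. It gives the sharp Stein--Tomas theorem for every adjoint orbit in the types above. We also prove the rootwise decay bound for spherical functions on every real semisimple group, uniformly up to the walls in both variables.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Previous results}
Sarnak \cite{Sa} raised the question of how Sogge's $L^p$ bounds \cite{So} improve for joint eigenfunctions of several operators. Tacy \cite{Ta} proved sharp bounds for joint quasimodes of $r$ operators whose characteristic hypersurfaces have independent normals and satisfy a curvature condition.

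The main example is the ring of invariant differential operators on a compact locally symmetric space of dimension $n$ and rank $r$. Suppose that the universal cover is irreducible and that the spectral parameter $\lambda$ stays in a closed cone of \emph{regular} directions. Marshall \cite{Ma} proved
\begin{equation}\label{marshall}
\frac{\|u\|_p}{\|u\|_2}\lesssim
\begin{cases}|\lambda|^{\frac{n-r}2(\frac12-\frac1p)},&2\le p\le p_c,\\
|\lambda|^{\frac{n-r}2-\frac np},&p_c\le p\le\infty,\end{cases}
\qquad p_c=\frac{2(n+r)}{n-r},
\end{equation}
with a logarithmic loss at $p_c$. Harris, Hou and Huang \cite{HHH} removed the logarithm in noncompact type. They also proved the endpoint case of Mockenhaupt's restriction theorem for regular orbits \cite{Mo}.

These results exclude the walls of the Weyl chamber, which is also where Tacy's independence hypothesis fails. On compact simple groups, Zhang \cite{Z1} proved the second line of \eqref{marshall} for all $\lambda$ when $p$ is large, and predicted it for all $p>p_c$ \cite{Z2}. That bound depends only on $|\lambda|$, and it is not sharp near the walls.

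\subsection{The sharp bound}
Let $U$ be a compact, connected, simply connected Lie group of dimension $n$ and rank $r$. Let $\fu$ be its Lie algebra, $\ft$ a Cartan subalgebra, $\Phi$ the set of roots and $W$ the Weyl group. We use an invariant inner product to regard roots and weights as elements of $\ft$. Write $\alpha(H)=\langle\alpha,H\rangle$ and $\fu=\ft\oplus\bigoplus_{\alpha>0}\fu_\alpha$.

The joint eigenfunctions on $U$ are the linear combinations of matrix coefficients of a single irreducible representation $\mathcal V_\lambda$, of highest weight $\lambda$. Let $C_p(\lambda)$ be the maximum of $\|u\|_p/\|u\|_2$ over these functions.

A \emph{frame} $s$ is an ordered basis $\gamma_1,\dots,\gamma_r$ of $\ft$ consisting of roots, together with numbers $s_1\ge\dots\ge s_r\ge1$. Let $\omega_1,\dots,\omega_r$ be the dual basis, and put
\[
E_j=\operatorname{span}(\gamma_1,\dots,\gamma_j),\qquad
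\fu_j=E_j\oplus\bigoplus_{\alpha\in\Phi^+\cap E_j}\fu_\alpha .
\]
For a root $\alpha$ and $\lambda\in\ft$ define
\[
s_\alpha=\max\{s_j:\alpha\in E_j\},\qquad
\tilde s_\alpha=\max\{s_j:\alpha\not\perp E_j\},\qquad
\mu_\alpha=\mu_\alpha(\lambda)=1+|\alpha(\lambda)|,
\]
\[
d(\lambda)=\prod_{\alpha>0}\mu_\alpha,\qquad
A(\lambda,s)=\prod_{\alpha>0}\frac{s_\alpha}{\mu_\alpha+s_\alpha},\qquad
V(\lambda,s)=\prod_{j=1}^r\frac1{s_j}\prod_{\alpha>0}\frac1{s_\alpha(\mu_\alpha+\tilde s_\alpha)}.
\]
By Weyl's formula, $d(\lambda)\asymp\dim\mathcal V_\lambda$ for dominant weights. Finally, set
\[
B_p(\lambda)=d(\lambda)\sup_s A(\lambda,s)^{1/2}\,V(\lambda,s)^{1/p}.
\]

\begin{thm}\label{main}
Let $2\le p\le\infty$. The following hold with constants independent of $\lambda$.
\begin{enumerate}
\item[(a)] $C_p(\lambda)\lesssim B_p(\lambda)$ for every dominant weight $\lambda$. Likewise, a joint eigenfunction on a compact manifold $\Gamma\backslash U_\C/U$, whose spectral parameter has real part $\lambda$, satisfies $\|u\|_p\lesssim B_p(\lambda)\|u\|_2$.
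\item[(b)] If every simple factor of $U$ has type $A$, $D$, $E$ or $G_2$, then
\[C_p(\lambda)\asymp B_p(\lambda)\quad\text{for every dominant weight }\lambda.\]
In all types, the lower bound holds with $\tilde s_\alpha$ replaced by $s^\sharp_\alpha=\max\{s_j:[\fu_\alpha,\fu_j]\ne0\}$.
\end{enumerate}
\end{thm}

The first consequence contains Zhang's prediction, including the endpoint.

\begin{cor}\label{small}
Let $U$ be simple, of any type. For every dominant weight $\lambda$,
\[
C_p(\lambda)\asymp(\dim\mathcal V_\lambda)^{\frac12-\frac1p}\quad(2\le p\le p_c),\qquad
C_p(\lambda)\lesssim(1+|\lambda|)^{\frac{n-r}2-\frac np}\quad(p_c\le p\le\infty).
\]
\end{cor}

For unitary groups the supremum can be evaluated for all $p$. Given $2\le p<\infty$ and positive integers $b_1\le\dots\le b_h$, put $q=\frac p2-1$ and
\[
\delta_p(b)=\frac qp\sum_{i<j}b_ib_j+\frac1p\max_{1\le l\le h}
\Big(1+q\sum_{i<j\le l}b_ib_j-\sum_{i\le l}b_i^2\Big)_+ .
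\]

\begin{cor}\label{sun}
Let $U=SU(N)$ and $\lambda=(\lambda_1\ge\dots\ge\lambda_N)$. Cut this sequence at every gap larger than $\tau$, and let $b(\tau)$ list the sizes of the blocks in increasing order. Then
\[C_p(\lambda)\asymp\exp\int_1^\infty\delta_p(b(\tau))\,\frac{d\tau}\tau .\]
\end{cor}

For example, on $SU(3)$ with gaps $x\ge y\ge1$,
\[C_p(\lambda)\asymp y^{\max(\frac32-\frac3p,\;3-\frac8p)}\,(x/y)^{\max(1-\frac2p,\;2-\frac8p)}.\]
The bounds of Sogge, Marshall and Tacy each have a single critical exponent. On the walls there can be several. For $SU(5)$ and $\lambda=t(2,1,0,0,0)$, the exponent $\delta_p(1,1,3)$ has kinks at both $p=4$ and $p=5$.

Call $L\subset\Phi^+$ a \emph{Levi set} if $L=\Phi^+\cap\operatorname{span}L$, and let $\rk L=\dim\operatorname{span}L$. For $M\subset\Phi^+$ put
\[
e_p(M,L)=\Big(\frac12-\frac1p\Big)\big(|\Phi^+\setminus M|+|L\setminus M|\big)
-\frac1p\big(\rk L+|L\cap M|+|M\setminus L^\perp|\big).
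\]

\begin{cor}\label{st}
Let $\lambda\in\ft$, $M=\{\alpha>0:\alpha(\lambda)=0\}$ and $p\geq 2$. The Fourier extension operator of the adjoint orbit of $\lambda$ maps $L^2$ to $L^p(\fu)$ if $e_p(M,L)\le e_p(M,\Phi^+)$ for all Levi sets $L$. In types $A,D,E,G_2$ this condition is also necessary. For the Grassmannian of $a$-planes in $\C^{a+b}$ it reads $p\ge2+2(a^2+b^2-1)/(ab)$.
\end{cor}

\subsection{Real groups}
Let $G$ be a connected real semisimple group with finite center and Cartan decomposition $\fg=\fk\oplus\fp$. Let $\fa\subset\fp$ be maximal abelian, with restricted roots $\Phi$, multiplicities $m_\alpha$ and Weyl group $W$. For $\lambda\in\fa$, let $\varphi_\lambda$ be the tempered spherical function, and let $\psi_\lambda(H)=\int_Ke^{i\langle k\lambda,H\rangle}dk$ be its flat analogue.

\begin{thm}\label{sph}
For all $\lambda,H\in\fa$,
\[
|\psi_\lambda(H)|\lesssim\sum_{w\in W}\prod_{\alpha>0}\big(1+|\alpha(H)\,\alpha(w\lambda)|\big)^{-m_\alpha/2}.
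\]
The same bound holds for $|\varphi_\lambda(\exp H)|$, for all $\lambda\in\fa$ and all $H$ in a fixed bounded set.
\end{thm}

This is the decay predicted by stationary phase. It was previously known in the following cases:
\begin{itemize}
\item $H$ in a compact equisingular set (Duistermaat, Kolk and Varadarajan \cite{DKV});
\item $\lambda$ in a regular cone (Marshall \cite{Ma});
\item $G=SL_3(\R)$ (Li \cite{Li});
\item $G$ complex (Brumley, Marshall, Matz and Peterson \cite{BMMP}; Li and Zhang \cite{LZ}).
\end{itemize}
For general $G$, the uniform bounds of Blomer--Pohl \cite{BP} and Matz--Templier \cite{MT} give only part of this decay. We use Theorem \ref{sph} to treat each singular direction on a general locally symmetric space.

\begin{thm}\label{real}
Let $G$ be simple and let $\Gamma\backslash G/K$ be a compact manifold. Let $\Omega$ be a compact subset of a relatively open face of the Weyl chamber. Let $M$ be the set of positive roots vanishing on that face, assume $\emptyset\ne M\ne\Phi^+$, and put $d=\sum_{\alpha\in\Phi^+\setminus M}m_\alpha$. A joint eigenfunction with spectral parameter $t\lambda+O(1)$, where $\lambda\in\Omega$ and $t\ge1$, satisfies
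\[\|u\|_p\lesssim t^{\frac d2(\frac12-\frac1p)}\|u\|_2\qquad(2\le p\le p_c).\]
\end{thm}

Since $d<n-r$, this improves on the exponent in \eqref{marshall} for $2<p\le p_c$.

Two questions are not settled here. In types $B$, $C$ and $F_4$, the upper and lower bounds of Theorem \ref{main} can differ when $p>p_c$. We also do not prove the full analogue of Theorem \ref{main} for real forms such as $SL_N(\R)$.

\subsection{Methods}
Theorem \ref{main} follows the Stein--Tomas scheme. The difficulty is that cutting the kernel near a spatial wall spreads its spectrum onto the spectral walls, where the multiplier is too large. We avoid this with a Littlewood--Paley decomposition in every root direction at once, in which different roots use disjoint lacunary sets of scales. Every piece then has its spectrum as far from the walls as its size allows.

Theorem \ref{sph} is proved by moving the contour of integration along the $\exp\fa$-action on the flag manifold, in imaginary time. A single contour works for all dominant $\lambda$ and $H$.

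\section{The upper bound}

Put $m=|\Phi^+|$ and $\pi=\prod_{\alpha>0}\alpha$. In Sections 2--4, $\psi_\lambda(Z)=\int_Ue^{i\langle k\lambda,Z\rangle}dk$ for $Z\in\fu$.

\subsection{Radial operators}
For regular $\lambda,H\in\ft$, Harish-Chandra's formula states that
\[
\psi_\lambda(H)=c\,\frac{e_\lambda(H)}{\pi(H)},\qquad
e_\lambda(H)=\frac1{\pi(\lambda)}\sum_{w\in W}\sgn(w)e^{i\langle w\lambda,H\rangle}.
\]
For a Schwartz function $f$ on $\ft$, let $f^\natural$ be the invariant function on $\fu$ that restricts to $\sum_w(f/\pi)\circ w$. This formula and Weyl's integration formula give
\begin{equation}\label{natural}\widehat{f^\natural}=c'(\hat f)^\natural.\end{equation}

Let $X$ be $U$, $U_\C/U$ or $\fu$. Use exponential coordinates on a small ball in $\fu$, and write the volume element as $J^2dZ$. The spherical function with parameter $\nu$ is $\psi_\nu/J$. On $U$ this is Kirillov's form of the character formula, and $\mathcal V_\lambda$ has parameter $\lambda+\rho$. On $U_\C/U$ it is \cite[Ch.~IV, Theorem 4.7]{He}.

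For an invariant function $\phi$ supported in the small ball, let $T_\phi$ be the operator on $X$ with radial kernel $\phi/J$. It is the spectral multiplier $\hat\phi(\nu)$. Hence
\begin{equation}\label{ends}
\|T_\phi\|_{1\to\infty}\lesssim\|\phi\|_\infty,\qquad\|T_\phi\|_{2\to2}\le\|\hat\phi\|_\infty .
\end{equation}

\begin{prop}\label{kernel}
Fix an invariant $\chi\in C_c^\infty(\fu)$ supported sufficiently near $0$. For all $\lambda\in\ft$ and $2\le p\le\infty$,
\[\|T_{\chi\psi_\lambda}\|_{p'\to p}\lesssim Q:=\sup_sA(\lambda,s)V(\lambda,s)^{2/p}.\]
\end{prop}

\subsection{A cancellation lemma}
For a frame $s$, let $\cQ=\{\sum_jz_js_j\gamma_j:z_j\in\C,\ |z_j|\le1\}$. In the next lemma the numbers $s_1\ge\dots\ge s_r$ need only be positive. The maximum principle in the spectral parameter is used for a related purpose in \cite{BMMP}.

\begin{lem}\label{cancel}
There is a constant $C_0$, depending only on $\Phi$, with the following property. If $\nu\in\ft_\C$ and $F$ is holomorphic near $\bigcup_w(w\nu+C_0\cQ)$, then
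\[
\Big|\frac1{\pi(\nu)}\sum_w\sgn(w)F(w\nu)\Big|\lesssim
\sum_w\frac{\sup_{w\nu+C_0\cQ}|F|}{\prod_{\alpha>0}(|\alpha(w\nu)|+s_\alpha)} .
\]
\end{lem}

\begin{proof}
Let $\Phi_j=\Phi\cap E_j$, with Weyl group $W_j$ and product of positive roots $\pi_j$. Put $F_j=\sum_{w\in W_j}(F/\pi_j)\circ w$. Its singularities on the walls are removable. We prove the corresponding statement for $F_j,W_j,\Phi_j$ by induction on $j$, enlarging $C_0$ at each step. The case $j=0$ is trivial.

Fix $\xi\in E_j$, depending only on $E_j$, on which no root of $\Phi_j$ vanishes. Choose $R\in[s_j,4^ms_j]$ so that none of the numbers $|\alpha(\nu)/\alpha(\xi)|$, $\alpha\in\Phi_j$, lies in $(R/2,2R)$. By the maximum principle, $|F_j(\nu)|\le|F_j(\nu')|$ for some $\nu'=\nu+z\xi$ with $|z|=R$. For $w\in W_j$ and $\alpha\in\Phi_j$,
\[|\alpha(w\nu')|\asymp|\alpha(w\nu)|+s_j .\]
Also $w\nu'-w\nu\in C\cQ$, because it is a vector of length $O(s_j)$ in $E_j\otimes\C$.

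Since $\pi_j/\pi_{j-1}$ is $W_{j-1}$-invariant,
\[F_j(\nu')=\sum_{v\in W_{j-1}\backslash W_j}\frac{F_{j-1}(v\nu')}{(\pi_j/\pi_{j-1})(v\nu')}.\]
Apply the inductive hypothesis at each $v\nu'$. The claim follows, because $s_\alpha=s_j$ on $\Phi_j\setminus\Phi_{j-1}$ and $s_\alpha\ge s_j$ on $\Phi_{j-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{kernel}}
For $p=\infty$ we have $Q=1$ and the claim is trivial. Let $p<\infty$. By continuity we may assume that $\lambda$ is regular.

\smallskip\emph{Step 1: the decomposition.}
Fix a large number $\Lambda$ depending only on $\Phi$. From the sequence $1,\Lambda,\Lambda^2,\dots$, delete every term that lies in an interval $(|\alpha(\lambda)|/\Lambda,\Lambda|\alpha(\lambda)|)$ with $\alpha\in\Phi$. At most $2m$ terms are deleted. Distribute the remaining terms cyclically among the positive roots. The root $\gamma$ receives a sequence $(\sigma_{\gamma,l})_{l\ge0}$ with
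\[1\le\sigma_{\gamma,0}\lesssim1,\qquad \Lambda\le\sigma_{\gamma,l+1}/\sigma_{\gamma,l}\lesssim1 .\]

Let $\kappa=2m+3$. Choose a function $\eta$ on $\R$ with $\hat\eta\in C_c^\infty(1,2)$ and $\eta(x)=1+O(|x|^\kappa)$. This prescribes finitely many moments of $\hat\eta$; such one-sided approximate identities appear in \cite{Ry}. For $\bl=(l_\gamma)\in\mathbb Z_{\ge0}^{\Phi^+}$ put
\[
g_\bl(H)=\prod_{\gamma>0}\Big[\eta\big(\sigma_{\gamma,l_\gamma}\gamma(H)\big)-\eta\big(\sigma_{\gamma,l_\gamma+1}\gamma(H)\big)\Big].
\]
The partial sums of $\sum_\bl g_\bl$ over cubes telescope. They converge boundedly and almost everywhere to $\eta_0(H)=\prod_\gamma\eta(\sigma_{\gamma,0}\gamma(H))$.

Fix $\bl$ and write
\[
\sigma_\gamma=\sigma_{\gamma,l_\gamma},\qquad u_\gamma=\sigma_\gamma|\gamma(H)|,\qquad
\Theta=\Theta_\bl(H)=\prod_{\gamma>0}\min(u_\gamma,u_\gamma^{-1}).
\]
Then
\begin{equation}\label{theta}|g_\bl|\lesssim\Theta_\bl^\kappa,\qquad\sum_\bl\Theta_\bl\lesssim1 .\end{equation}

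Associate a frame $s$ to $\bl$ as follows. Let $\gamma_j$ be the positive root outside $E_{j-1}$ for which $\sigma_\gamma$ is largest, and let $s_j=\sigma_{\gamma_j}$. Then
\[
\sigma_\alpha\le s_\alpha,\qquad\tilde s_\alpha=\max_{\gamma\not\perp\alpha}\sigma_\gamma,\qquad
s_j=\max_{\gamma\not\perp\omega_j}\sigma_\gamma .
\]
Put $R=1+\max_js_j|\gamma_j(H)|$, so that $R\le2/\Theta$. Expanding $\alpha$ in the basis $(\gamma_j)$ gives $s_\alpha|\alpha(H)|\lesssim R$. Therefore
\begin{equation}\label{defect}
D_\bl:=\prod_{\alpha>0}\frac{s_\alpha}{\sigma_\alpha}\lesssim\frac{R^m}{\prod_\alpha u_\alpha}\lesssim\Theta^{-m-1}.
\end{equation}

\smallskip\emph{Step 2: the spectrum avoids the walls.}
A point $\zeta\in\operatorname{supp}\hat g_\bl$ has the form $\sum_\gamma x_\gamma\gamma$, where $x_\gamma\in[b_\gamma,2b_\gamma]$ and the $b_\gamma\asymp\sigma_\gamma$ are distinct undeleted powers of $\Lambda$. Consider the sums
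\[
\alpha(w\lambda)+\sum_\gamma x_\gamma\langle\alpha,\gamma\rangle
\qquad\text{and}\qquad\sum_\gamma x_\gamma\langle\omega_j,\gamma\rangle .
\]
In each of them, any two nonzero terms differ in size by a factor at least $c\Lambda$, where $c$ depends only on $\Phi$. If $\Lambda$ is large, the largest term dominates. Hence
\begin{equation}\label{generic}
|\alpha(w\lambda+\zeta)|\asymp\mu_\alpha(w\lambda)+\tilde s_\alpha,\qquad|\langle\omega_j,\zeta\rangle|\asymp s_j .
\end{equation}

\smallskip\emph{Step 3: splitting the Weyl sum.}
Partition $W$ into the classes $\mathcal C$ of the equivalence relation generated by
\[(w\lambda+C_0\cQ)\cap(w'\lambda+C_0\cQ)\ne\emptyset .\]
Since $|\alpha|\lesssim\tilde s_\alpha$ on $\cQ$, the numbers $V(w\lambda,s)$ are comparable within a class. Choose $w\in\mathcal C$ maximizing $A(w\lambda,s)$, and put $A_{\bl,\mathcal C}=A(w\lambda,s)$ and $V_{\bl,\mathcal C}=V(w\lambda,s)$. The group $W$ permutes the frames, so
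\begin{equation}\label{byQ}A_{\bl,\mathcal C}V_{\bl,\mathcal C}^{2/p}\le Q .\end{equation}

Let $e_{\mathcal C}$ be the part of the sum defining $e_\lambda$ with $w\in\mathcal C$. Fix $H$. Let $F(\nu)=e^{i\langle\nu,H\rangle}$ near the boxes $w\lambda+C_0\cQ$ with $w\in\mathcal C$, and let $F=0$ near the other boxes. On the smaller boxes $w\lambda+C_0\cQ/R$ we have $|F|\lesssim1$. Lemma \ref{cancel}, applied with the scales $s_j/R$, gives
\[|e_{\mathcal C}(H)|\lesssim R^mA_{\bl,\mathcal C}\prod_{\alpha>0}s_\alpha^{-1}.\]

Put $f_{\bl,\mathcal C}=g_\bl e_{\mathcal C}$. By \eqref{theta},
\[|f_{\bl,\mathcal C}|\lesssim A_{\bl,\mathcal C}\,\Theta^{m+3}\prod_{\alpha>0}s_\alpha^{-1}.\]
Since $\prod_\alpha s_\alpha|\alpha(H)|\ge\prod_\alpha u_\alpha\ge\Theta$, it follows that
\begin{equation}\label{sup}|f_{\bl,\mathcal C}/\pi|\lesssim A_{\bl,\mathcal C}\,\Theta_\bl .\end{equation}
Integrating in the coordinates $\gamma_j(H)$ gives $\int_\ft\Theta^2\lesssim\prod_js_j^{-1}$. So \eqref{defect} yields
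\[\|f_{\bl,\mathcal C}\|_1\lesssim A_{\bl,\mathcal C}D_\bl^{-1}\prod_js_j^{-1}\prod_{\alpha>0}s_\alpha^{-1}.\]
The function $\hat f_{\bl,\mathcal C}$ is supported in $\bigcup_{w\in\mathcal C}(w\lambda+\operatorname{supp}\hat g_\bl)$. The first part of \eqref{generic} therefore gives
\begin{equation}\label{mult}|\hat f_{\bl,\mathcal C}/\pi|\lesssim A_{\bl,\mathcal C}V_{\bl,\mathcal C}D_\bl^{-1}.\end{equation}

\smallskip\emph{Step 4: overlap.}
For every $\nu\in\ft$,
\begin{equation}\label{overlap}\sum_{(\bl,\mathcal C):\ \hat f_{\bl,\mathcal C}(\nu)\ne0}D_\bl^{-1}\lesssim1 .\end{equation}
To see this, fix $w$ and the ordered basis $(\gamma_j)$, for which there are finitely many choices. If $\nu-w\lambda\in\operatorname{supp}\hat g_\bl$, the second part of \eqref{generic} leaves $O(1)$ choices for $s_1,\dots,s_r$. Once the frame is fixed, the sum of $\prod_\alpha\sigma_\alpha/s_\alpha$ over $\sigma_\alpha\le s_\alpha$ is bounded by a product of geometric series.

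\smallskip\emph{Step 5: interpolation.}
Let $\theta=2/p$. Summing over a finite cube of indices $\bl$, define
\[f_z=\sum_{\bl,\mathcal C}A_{\bl,\mathcal C}^{\,z/\theta-1}f_{\bl,\mathcal C}.\]
For $\operatorname{Re}z=0$, \eqref{sup} and \eqref{theta} give $\|f_z^\natural\|_\infty\lesssim1$. For $\operatorname{Re}z=1$, \eqref{natural}, \eqref{byQ}, \eqref{mult} and \eqref{overlap} give $\|\widehat{f_z^\natural}\|_\infty\lesssim Q^{1/\theta}$.

Both bounds persist after multiplication by a fixed invariant $\chi_1\in C_c^\infty(\fu)$ supported in the small ball. By \eqref{ends} and Stein's interpolation theorem \cite{St},
\[\|T_{\chi_1f_\theta^\natural}\|_{p'\to p}\lesssim Q .\]
As the cube grows, $f_\theta^\natural$ converges boundedly and almost everywhere to $c^{-1}\eta_1\psi_\lambda$. Here $\eta_1$ is the invariant extension of $\sum_w\eta_0\circ w$. It is smooth by the smooth Chevalley theorem \cite{Da}, and $\eta_1(0)=|W|$. Only finitely many functions $\eta_1$ occur as $\lambda$ varies. Taking $\chi_1=\chi/\eta_1$ completes the proof. \qed

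\subsection{Proof of Theorem \ref{main}(a)}
Choose $\chi$ with $\hat\chi\ge0$ everywhere and $\hat\chi\ge1$ on the ball of radius $2+|\rho|$. The multiplier of $T_{\chi\psi_\lambda}$ is $\int_U\hat\chi(\nu-k\lambda)\,dk\ge0$.

We have $|e^{\ad Y}\lambda-\lambda|\le|[Y,\lambda]|$. This is at most $1$ when each component $Y_\alpha\in\fu_\alpha$ has length at most $c/\mu_\alpha$. So the multiplier is $\gtrsim d(\lambda)^{-2}$ on the ball $|\nu-\lambda|\le1+|\rho|$. If $P_\lambda$ is the spectral projector on $X$ for this ball, then
\[\|P_\lambda f\|_2^2\lesssim d(\lambda)^2\langle T_{\chi\psi_\lambda}f,f\rangle\lesssim B_p(\lambda)^2\|f\|_{p'}^2 .\]
By duality $\|P_\lambda\|_{2\to p}\lesssim B_p(\lambda)$. For $X=U$ this is the first assertion. For quotients we use the following standard lemma.

\begin{lem}\label{quot}
Let $u$ be a joint eigenfunction with parameter $\nu$ on a compact manifold $\Gamma\backslash G/K$. There is an invariant operator $S$ on $G/K$, with kernel supported in a fixed ball, such that $Su=u$ and whose multiplier at real $\xi$ is $O_k\big(\sum_w(1+|w\xi-\operatorname{Re}\nu|)^{-k}\big)$ for every $k$.

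Moreover, every invariant operator $S'$ with kernel supported in a fixed ball satisfies
\[\|S'u\|_p\lesssim\|S'\|_{L^2(G/K)\to L^p(G/K)}\|u\|_2 .\]
\end{lem}

\begin{proof}
The imaginary parts of the spectral parameters are bounded. Fix a Paley--Wiener function $h$ with $h(0)=1$, and take the multiplier $1-\prod_w(1-h(w\xi-\nu))$. It is $W$-invariant, equals $1$ at $\nu$, and has the stated decay. Its kernel has bounded support by the spherical Paley--Wiener theorem \cite[Ch.~IV, \S7]{He}. For the last claim, lift $u$ to $G/K$ and cut it off to a large fixed neighbourhood of a compact fundamental set.
\end{proof}

The function $B_p$ is $W$-invariant, and $B_p(\lambda')\lesssim(1+|\lambda-\lambda'|)^CB_p(\lambda)$. Cutting the multiplier of $S$ into pieces of unit size therefore gives $\|S\|_{2\to p}\lesssim B_p(\operatorname{Re}\nu)$ on $U_\C/U$. This proves (a). \qed

\section{The lower bound}

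In types $A,D,E,G_2$, the sum and difference of two orthogonal roots are never roots. Hence $s_\alpha^\sharp=\tilde s_\alpha$ in these types, and it suffices to prove the last assertion of Theorem \ref{main}(b).

Fix a frame $s$ and a dominant $\lambda\in\ft$. Write $\lambda=\sum_a\lambda_a\varpi_a$, numbering the fundamental weights so that $\ell_a:=1+\lambda_a$ is nonincreasing. For $\alpha>0$, let $a(\alpha)$ be the least $a$ with $\alpha(\varpi_a)\ne0$, and let $j(\alpha)$ be the least $j$ with $\alpha\in E_j$. Then $\mu_\alpha\asymp\ell_{a(\alpha)}$ and $s_\alpha=s_{j(\alpha)}$.

\subsection{A Knapp example}
Let $\cF=U/\exp\ft$, with base point $o$ and invariant probability measure. For $x=ko$ write $x\varpi_a=\operatorname{Ad}(k)\varpi_a$. Let $y_\alpha(x)$ be the $\fu_\alpha$-component of $x\varpi_{a(\alpha)}$. The differential of $(y_\alpha)_{\alpha>0}$ at $o$ is block diagonal and invertible, so these functions are coordinates near $o$. Put
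\[\cZ_{aj}=\{x:\ y_\alpha(x)=0\text{ whenever }a(\alpha)\le a\text{ and }j(\alpha)\ge j\}.\]
We claim that
\begin{equation}\label{flat}x\varpi_a\in\varpi_a+\fu_{j-1}\qquad\text{for }x\in\cZ_{aj}\text{ near }o .\end{equation}
Indeed, consider the points $x=e^Ye^{Y'}o$ with
\[Y\in\bigoplus_{j(\alpha)<j}\fu_\alpha,\qquad Y'\in\bigoplus_{j(\alpha)\ge j,\ a(\alpha)>a}\fu_\alpha .\]
They satisfy $x\varpi_{a'}\in\varpi_{a'}+\fu_{j-1}$ for all $a'\le a$, so they lie in $\cZ_{aj}$. Near $o$ they form a submanifold of the same dimension as $\cZ_{aj}$. This proves \eqref{flat}.

Let $\vartheta_{aj}=\min(1,(s_j/\ell_a)^{1/2})$, which is nondecreasing in $a$ and nonincreasing in $j$. For small fixed $c$ and $\epsilon$ define
\begin{align*}
\Sigma&=\{x:\ |y_\alpha(x)|\le c\,\vartheta_{a(\alpha)j(\alpha)}\text{ for all }\alpha>0\},\\
\mathcal R&=\Big\{\sum_jz_j\omega_j+\sum_{\alpha>0}Z_\alpha:\ |z_j|\le\frac\epsilon{s_j},\ \ Z_\alpha\in\fu_\alpha,\ \
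|Z_\alpha|\le\frac{\epsilon}{(s_\alpha(\mu_\alpha+s^\sharp_\alpha))^{1/2}}\Big\}.
\end{align*}
Since $\dim\fu_\alpha=2$, we have $|\Sigma|\asymp A(\lambda,s)$ and $|\mathcal R|\asymp V^\sharp(\lambda,s)$, where $V^\sharp$ is defined using $s_\alpha^\sharp$. Every $x\in\Sigma$ is within $O(\vartheta_{aj})$ of $\cZ_{aj}$.

\begin{lem}\label{knapp}
For $x\in\Sigma$, $Z\in\mathcal R$ and every $a$,
\[\ell_a|\langle x\varpi_a-\varpi_a,Z\rangle|\lesssim\epsilon,\qquad\ell_a^{1/2}|[x\varpi_a,Z]|\lesssim\epsilon .\]
\end{lem}

\begin{proof}
By linearity we may take $Z=zY$, where either $Y=\omega_j$, or $Y$ is a unit vector in $\fu_\alpha$ and $j=j(\alpha)$. Put $F(x)=\langle x\varpi_a-\varpi_a,Y\rangle$. Then $|dF(x)|\lesssim|[x\varpi_a,Y]|$. Since $Y\perp\fu_{j-1}$, \eqref{flat} shows that $F$ vanishes on $\cZ_{aj}$.

Suppose first that $Y\in\fu_\alpha$ and $\alpha(\varpi_a)\ne0$. Then $|z|\lesssim\epsilon(s_j\ell_a)^{-1/2}$. The bounds $|F|\lesssim\vartheta_{aj}$ and $|[x\varpi_a,Y]|\lesssim1$ suffice.

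In the remaining cases $Y$ commutes with $\varpi_a$. Let $j'\le j$ be the least index with $[Y,\fu_{j'}]\ne0$; for $Y=\omega_j$ this is $j$. Then $|z|\le\epsilon(s_js_{j'})^{-1/2}$. By \eqref{flat}, $[x\varpi_a,Y]$ vanishes on $\cZ_{aj'}$. So it is $O(\vartheta_{aj'})$ within distance $O(\vartheta_{aj})$ of $\Sigma$. Integrating $dF$ from $\cZ_{aj}$ gives $|F|\lesssim\vartheta_{aj}\vartheta_{aj'}$ on $\Sigma$. Both estimates follow.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}
Let $v_a$ be a unit highest weight vector of $\mathcal V_{\varpi_a}$. For small $Z\in\fu$,
\begin{equation}\label{coh}\log\langle e^Zv_a,v_a\rangle=i\langle\varpi_a,Z\rangle+O(|[\varpi_a,Z]|^2).\end{equation}
To see this, write $Z=Z'+Z''$, with $Z'$ in the centralizer of $\varpi_a$ and $Z''$ orthogonal to it. Then $Z'v_a=i\langle\varpi_a,Z\rangle v_a$ and $\langle Z''v_a,v_a\rangle=0$. So the term linear in $Z''$ vanishes. Finally, $|Z''|\asymp|[\varpi_a,Z]|$.

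Now let $\lambda$ be integral, and realize $\mathcal V_\lambda$ as the representation generated by $v=\bigotimes_av_a^{\otimes\lambda_a}$. Define
\[u(g)=\int_\Sigma\langle gkv,kv\rangle\,d(ko)=\tr(g\Pi),\qquad\Pi=\int_\Sigma(kv)(kv)^*\,d(ko).\]
By \eqref{coh} and Lemma \ref{knapp}, $u(e^Z)=|\Sigma|e^{i\langle\lambda,Z\rangle}(1+O(\epsilon))$ for $Z\in\mathcal R$. Hence $\|u\|_p\gtrsim|\Sigma||\mathcal R|^{1/p}$.

By Schur's lemma $0\le\Pi\le(\dim\mathcal V_\lambda)^{-1}$, and $\tr\Pi=|\Sigma|$. Schur orthogonality gives
\[\|u\|_2^2=\frac{\tr\Pi^2}{\dim\mathcal V_\lambda}\le\frac{|\Sigma|}{(\dim\mathcal V_\lambda)^2}.\]
Thus $C_p(\lambda)\gtrsim d(\lambda)A(\lambda,s)^{1/2}V^\sharp(\lambda,s)^{1/p}$, uniformly in $s$. \qed

\section{Evaluating the supremum}

For $\tau\ge1$ put $M_\tau=\{\alpha>0:\mu_\alpha\le\tau\}$ and $L_\tau=\{\alpha>0:s_\alpha>\tau\}$. The $L_\tau$ form a decreasing family of Levi sets that is eventually empty. Every such family comes from a frame, apart from its values at the jumps. Moreover $\rk L_\tau=\#\{j:s_j>\tau\}$, and $\tilde s_\alpha>\tau$ exactly when $\alpha\not\perp L_\tau$.

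Replace sums by maxima in $A$ and $V$, and use $\log x=\int_1^xd\tau/\tau$. This gives
\begin{equation}\label{layer}
d(\lambda)A(\lambda,s)^{1/2}V(\lambda,s)^{1/p}\asymp\exp\int_1^\infty e_p(M_\tau,L_\tau)\,\frac{d\tau}\tau .
\end{equation}
In the definition of $M_\tau$, the $\mu_\alpha$ may be replaced by any comparable numbers that are at least $1$.

We use the following inequality of Clerc \cite[Proposition 6.2]{Cl}; see also \cite[\S4]{HHH}. For an irreducible symmetric space of dimension $n$ and rank $r$, and a Levi set $L\ne\emptyset,\Phi^+$, one has $\sum_{\alpha\in L}m_\alpha<\frac{n-r}r\rk L$. Consequently, for $2\le p\le p_c$,
\begin{equation}\label{clerc}
\Big(\frac12-\frac1p\Big)\sum_{\alpha\in L}m_\alpha-\frac2p\rk L\le0,
\quad\text{with strict inequality if }L\ne\emptyset,\Phi^+ .
\end{equation}

\begin{proof}[Proof of Corollary \ref{small}]
Here $m_\alpha=2$. For $p\le p_c$, \eqref{clerc} gives $e_p(M,L)\le e_p(M,\emptyset)$ for all $M$ and $L$. So the frame with all $s_j=1$ is extremal up to a constant, and $B_p(\lambda)\asymp d(\lambda)^{1/2-1/p}$. For this frame $s_\alpha^\sharp=\tilde s_\alpha$, so the lower bound matches in every type. The case $p\ge p_c$ follows from H\"older's inequality and $B_\infty(\lambda)=d(\lambda)\lesssim(1+|\lambda|)^{(n-r)/2}$.
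\end{proof}

\begin{proof}[Proof of Corollary \ref{sun}]
Positive roots are pairs in $\{1,\dots,N\}$, and Levi sets are partitions. Replace $\mu_\alpha$ by the maximum of $1$ and the gaps of $\lambda$ between the two indices of $\alpha$. Then $M_\tau$ is the partition into blocks described in the statement.

Fix a partition $M$ with block sizes $b=(b_1,\dots,b_h)$. For a nonempty set $I$ of indices, let $k=k(I)\in\mathbb Z^h$ count its elements in each block. Put
\[P(k,k')=\sum_{i\ne j}k_ik'_j,\qquad G_M(I)=1+\tfrac q2P(k,k)-k\cdot b .\]
Call the parts of $L$ with at least two elements its \emph{clusters}. Counting pairs gives
\[
p\,e_p(M,L)=q|\Phi^+\setminus M|+G_M(L),\qquad
G_M(L)=\sum_IG_M(I)+\sum_{\{I,I'\}}k(I)\cdot k(I'),
\]
where the sums run over clusters and over unordered pairs of distinct clusters.

\smallskip\emph{At most one cluster is needed.}
Take a maximizer $L$ of $G_M$ with the fewest clusters. Suppose it has two clusters $I,I'$, with vectors $k,k'$. Deleting $I$ strictly decreases $G_M(L)$. Since the vectors of all the clusters sum to at most $b$, this gives
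\[qP(k,k)>2(|k|^2-1).\]
The same holds for $k'$. Merging $I$ and $I'$ changes $G_M(L)$ by $qP(k,k')-k\cdot k'-1$. We show that this is nonnegative, which contradicts the choice of $L$.

If $|k|^2,|k'|^2\ge3$, use $P(k,k')\ge|I||I'|-|k||k'|\ge(P(k,k)P(k',k'))^{1/2}$. It gives
\[qP(k,k')\ge\tfrac43|k||k'|\ge k\cdot k'+1 .\]
Otherwise we may assume $|k|^2=2$. Then $I$ is a pair of indices from two different blocks, and $q>1$. Put $x=k\cdot k'\le|I'|$, so that $P(k,k')=2|I'|-x$. If $x<|I'|$ we are done. If $x=|I'|$, then $I'$ lies in the same two blocks, so $P(k',k')\le|k'|^2$. Deleting both clusters gives
\[q\big(1+\tfrac12P(k',k')\big)>|k'|^2+x\ge P(k',k')+2 .\]
Hence $q>2$, and $qP(k,k')=qx\ge x+1$.

\smallskip\emph{The best cluster.}
The empty Levi set has value $0$. Suppose the maximum is positive. The function $G_M(I)$ is affine in each $k_i$, and it is nonpositive when $I$ meets only one block. So some maximizer $I$ is a union of at least two whole blocks.

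If $I$ contains a block of size $b_i$, then $q(|I|-b_i)\ge b_i$, since removing that block cannot increase $G_M$. Adding an omitted block of size $b_j\le b_i$ would then increase $G_M$ by $b_j(q|I|-b_j)>0$. So $I$ consists of the $l$ smallest blocks for some $l$. This proves
\begin{equation}\label{maxL}\max_Le_p(M,L)=\delta_p(b).\end{equation}

\smallskip\emph{The maximizers can be nested.}
Let $M\subset M'$, and let $I'$ be a maximizing cluster for $M'$ with positive value. Then $G_M(I')\ge G_{M'}(I')>0$. Let $I$ be a maximizing cluster for $M$. It meets $I'$, since otherwise the two clusters together would give a larger value.

The number $G_M(I)-1$ is $q$ times the number of pairs in $I$ from different blocks, minus the sum over $x\in I$ of the size of the block containing $x$. Hence
\[G_M(I\cup I')-G_M(I)\ge G_{M'}(I')-G_{M'}(I\cap I')\ge0 .\]
So $I\cup I'$ is also a maximizer for $M$. Starting from large $\tau$, and taking $L_\tau=\emptyset$ while the maximum is zero, we obtain a decreasing family of maximizers. The corollary follows from \eqref{layer}, \eqref{maxL} and Theorem \ref{main}.
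\end{proof}

\begin{proof}[Proof of Corollary \ref{st}]
We may take $\lambda$ dominant. The extension operator has the same norm as $\mathcal E_\lambda g(Z)=\int_\cF g(x)e^{i\langle x\lambda,Z\rangle}dx$. Put $\Delta=\max_Le_p(M,L)-e_p(M,\Phi^+)\ge0$. Since $e_p(M,\Phi^+)=|\Phi^+\setminus M|-n/p$, \eqref{layer} gives
\[\sup_sA(t\lambda,s)^{1/2}V(t\lambda,s)^{1/p}\asymp_\lambda t^{\Delta-n/p}\qquad(t\ge1).\]

Suppose $\Delta=0$. Apply Proposition \ref{kernel} on $X=\fu$ to $t\lambda$, with $\chi(0)=1$, and rescale. Convolution with $\chi(\cdot/t)\psi_\lambda$ is then bounded from $L^{p'}$ to $L^p$ uniformly in $t$. Letting $t\to\infty$ bounds $\mathcal E_\lambda\mathcal E_\lambda^*$.

Conversely, in types $A,D,E,G_2$, test $\mathcal E_{t\lambda}$ on $1_\Sigma$. Lemma \ref{knapp} gives
\[t^{-n/p}\|\mathcal E_\lambda\|=\|\mathcal E_{t\lambda}\|\gtrsim t^{\Delta-n/p},\]
so boundedness forces $\Delta=0$. The Grassmannian case follows from \eqref{maxL}.
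\end{proof}

\section{Spherical functions: proof of Theorem \ref{sph}}

Let $\cF=K/Z_K(\fa)$, on which $G$ acts through the Iwasawa decomposition $G=K(\exp\fa)N$. For $x=kZ_K(\fa)$ and $\lambda\in\fa$, write $x\lambda=\operatorname{Ad}(k)\lambda$. Decompose $\fp=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha$, and use the Killing form as inner product on $\fp$.

In this section $\omega_1,\dots,\omega_r$ is the basis dual to the simple roots, and $\xi=\sum_j\omega_j$. By Weyl invariance we may assume
\[\lambda=\sum_a\lambda_a\omega_a,\qquad H=\sum_jh_j\omega_j,\qquad\lambda_a,h_j\ge0 .\]
Put
\[f_{aj}(x)=\langle x\omega_a,\omega_j\rangle,\qquad q_{aj}(x)=|[x\omega_a,\omega_j]|^2\asymp|df_{aj}(x)|^2 .\]
The phase of $\psi_\lambda(H)$ is $\sum_{a,j}\lambda_ah_jf_{aj}$.

We use one fact from \cite[\S1]{DKV}: each $f_{aj}$ is a Morse--Bott function. Thus its critical set $\mathcal C_{aj}$ is a finite disjoint union of compact submanifolds, and
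\begin{equation}\label{mb}q_{aj}\asymp\operatorname{dist}(\cdot,\mathcal C_{aj})^2 .\end{equation}

\subsection{One flow increases all the phases}
For $Y\in\fp$, let $|\ad Y|$ be the nonnegative square root of $(\ad Y)^2$ on $\fp$. For $Z\in\fp$ and dominant $\omega\in\fa$,
\begin{equation}\label{velocity}\frac d{d\tau}\Big|_{\tau=0}(e^{\tau Z}x)\omega=|\ad(x\omega)|\,Z .\end{equation}
By $K$-equivariance it suffices to check this at the base point. There both sides vanish for $Z\in\fa$. Let $Z=E-\theta E$, where $E\in\fg_\alpha$, $\alpha>0$, and $\theta$ is the Cartan involution. The Iwasawa $\fk$-component of $Z$ is $-(E+\theta E)$, and $[-(E+\theta E),\omega]=\alpha(\omega)Z$. This proves \eqref{velocity}.

By \eqref{velocity}, the action descends to the orbit $K\omega_a$, and $\mathcal C_{aj}$ is the preimage of the fixed set of $\exp(\R\omega_j)$ in that orbit. So $\mathcal C_{aj}$ is invariant under the abelian group $\exp\fa$. With \eqref{mb} this gives
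\begin{equation}\label{inv}q_{aj}(e^Zx)\asymp q_{aj}(x)\qquad\text{for $Z$ in a bounded subset of }\fa .\end{equation}

\begin{lem}\label{positive}
For all $a,j$ and $x$, we have $\frac d{d\tau}\big|_{\tau=0}f_{aj}(e^{\tau\xi}x)\gtrsim q_{aj}(x)$.
\end{lem}

\begin{proof}
Let $Y\in\fp$, and let $Z,Z'\in\fa$ be dominant. The compact group with Lie algebra $\fk+i\fp$ acts on $\fp+i\fk$ by its adjoint action. No root of $\fg_\C$ takes opposite signs on $Z$ and $Z'$, so they lie in a common closed Weyl chamber of this group. Hence the maximum of $\langle\cdot,Z'\rangle$ on the orbit of $Z$ is attained at $Z$. For real $t$ this gives
\[\langle\cos(t\ad Y)Z,Z'\rangle=\langle e^{it\ad Y}Z,Z'\rangle\le\langle Z,Z'\rangle .\]
Since $|y|=c\int_0^\infty(1-\cos ty)\,t^{-2}dt$ with $c>0$, we obtain $\langle|\ad Y|Z,Z'\rangle\ge0$.

Take $Y=x\omega_a$, $Z=\xi-\omega_j$ and $Z'=\omega_j$. By \eqref{velocity}, the derivative in the lemma equals
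\[\langle|\ad Y|\xi,\omega_j\rangle\ge\langle|\ad Y|\omega_j,\omega_j\rangle\ge\|\ad Y\|^{-1}q_{aj}(x).\qedhere\]
\end{proof}

\subsection{Moving the contour}
Let $J_z$ be the Jacobian of $x\mapsto e^{z\xi}x$. The functions $J_z(x)$ and $f_{aj}^z(x)=f_{aj}(e^{z\xi}x)$ are real analytic in $(z,x)$. Since $\cF$ is compact, they extend holomorphically in $z$ to a fixed disc about $0$.

For real $z$, the function $f_{aj}^z-f_{aj}$ and its differential vanish on $\mathcal C_{aj}$, because the flow preserves each component of this critical set. By analytic continuation the same holds for complex $z$. By \eqref{mb}, $f_{aj}^z-f_{aj}=O(q_{aj})$ uniformly on a smaller disc. Cauchy's estimate gives
\[f_{aj}^{i\epsilon}=f_{aj}+i\epsilon\,\partial_zf_{aj}^z\big|_{z=0}+O(\epsilon^2q_{aj}).\]
By Lemma \ref{positive}, we can fix $\epsilon>0$ such that
\begin{equation}\label{imag}\operatorname{Im}f_{aj}^{i\epsilon}\ge c\,q_{aj}\quad\text{on }\cF,\text{ for all }a,j .\end{equation}

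For real $z$, a change of variables gives
\[\psi_\lambda(H)=\int_\cF\exp\Big(i\sum_{a,j}\lambda_ah_jf_{aj}^z(x)\Big)J_z(x)\,dx .\]
The identity persists at $z=i\epsilon$. By \eqref{imag},
\begin{equation}\label{gauss}|\psi_\lambda(H)|\lesssim\int_\cF\exp\Big(-c\sum_{a,j}\lambda_ah_jq_{aj}(x)\Big)dx .\end{equation}

For $\varphi_\lambda$ we use Harish-Chandra's integral $\varphi_\lambda(g)=\int_Ke^{\langle i\lambda-\rho,\mathsf H(gk)\rangle}dk$, where $\mathsf H$ is the Iwasawa projection. The cocycle property of $\mathsf H$ gives
\[\frac d{d\tau}\langle\omega,\mathsf H(e^{\tau H}k)\rangle=\langle(e^{\tau H}x)\omega,H\rangle .\]
Write $\rho=\sum_a\rho_a\omega_a$. Since $e^{\tau H}$ commutes with $e^{z\xi}$, the same change of variables yields
\[
\varphi_\lambda(e^H)=\int_\cF\exp\Big(\sum_{a,j}(i\lambda_a-\rho_a)h_j\int_0^1f_{aj}^z(e^{\tau H}x)\,d\tau\Big)J_z(x)\,dx .
\]
Take $z=i\epsilon$. For bounded $H$ the terms containing $\rho$ are bounded. By \eqref{imag} and \eqref{inv}, $|\varphi_\lambda(e^H)|$ also satisfies \eqref{gauss}.

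\subsection{Estimating the positive integral}
Let $x_w\in\cF$ be the point corresponding to $w\in W$. For each $\alpha>0$, choose $a$ with $\alpha(w\omega_a)\ne0$ and $\lambda_a$ maximal, and choose $j$ with $\alpha(\omega_j)\ne0$ and $h_j$ maximal. Then $\lambda_ah_j\gtrsim|\alpha(w\lambda)\alpha(H)|$.

Let $y_\alpha(x)$ be the $\fp_\alpha$-component of $x\omega_a$. Then
\[q_{aj}(x)=\sum_{\beta>0}\beta(\omega_j)^2|(x\omega_a)_\beta|^2\ge|y_\alpha(x)|^2 .\]
The differential of $(y_\alpha)_{\alpha>0}$ at $x_w$ is block diagonal and invertible, because $\alpha(w\omega_a)\ne0$. Only finitely many such maps arise as $\lambda$ varies. So they are all coordinate systems, with uniformly bounded Jacobians and inverse Jacobians, on one fixed neighbourhood $O_w$ of $x_w$. For any $c>0$, the integral in \eqref{gauss} over $O_w$ is therefore at most a constant times
\[
\prod_{\alpha>0}\int_{y\in\fp_\alpha,\ |y|\lesssim1}e^{-c'|\alpha(w\lambda)\alpha(H)||y|^2}dy
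\lesssim\prod_{\alpha>0}\big(1+|\alpha(w\lambda)\alpha(H)|\big)^{-m_\alpha/2}.
\]

By the Bruhat decomposition, every trajectory $e^{\tau\xi}x$ converges to some $x_w$ as $\tau\to\infty$. By compactness, finitely many sets $e^{-\tau\xi}O_w$ cover $\cF$. This cover is independent of $\lambda$ and $H$. By \eqref{inv}, the integral over each of these sets is bounded by a constant times the integral over $O_w$ with a smaller $c$. Theorem \ref{sph} follows. \qed

\section{Proof of Theorem \ref{real}}

We may assume that $t$ is large. Put
\[\Psi(H)=\sum_w\prod_{\alpha\in\Phi^+\setminus M}(1+t|\alpha(wH)|)^{-m_\alpha/2}.\]
Let $S$ be the operator of Lemma \ref{quot}, and let $k$ be the kernel of $SS^*$, which has bounded support. The Plancherel density is $O(\prod_{\alpha>0}(1+|\alpha(\nu)|)^{m_\alpha})$. In the inversion formula for $k$, the parameters at distance more than $ct$ from $W(t\lambda)$ contribute $O(t^{-\infty})$. Theorem \ref{sph} applied to the other parameters gives
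\[|k(e^H)|\lesssim t^d\,\Psi(H).\]

Fix a $W$-invariant Paley--Wiener function $h$ with no zeros on $\Omega$. Let $S_1$ be the operator with multiplier $\Xi(\nu/t)$, where
\[\Xi(\nu)=h(\nu)\sum_w\prod_{\alpha\in\Phi^+\setminus M}\alpha(w\nu)^{2m_\alpha}.\]
Its kernel is $O(t^n)$ and is supported in a ball of radius $O(1/t)$, so it is bounded in $L^1$. The eigenvalue of $S_1$ on $u$ has absolute value $\gtrsim1$. By Lemma \ref{quot}, it suffices to show that
\[\|S_1S\|_{2\to p}^2=\|S_1S_1^*SS^*\|_{p'\to p}\lesssim t^{d(\frac12-\frac1p)}\qquad\text{on }G/K .\]
For $a,y\ge0$ we have $a^{2}(1+ay)^{-1/2}\le(1+a)^{2}(1+y)^{-1/2}$. So Theorem \ref{sph} also gives
\begin{equation}\label{xi}|\Xi(\nu/t)\,\varphi_{\nu}(e^H)|\lesssim\Psi(H)\qquad\text{for all }\nu\in\fa\text{ and bounded }H .\end{equation}

Let $\alpha_1,\dots,\alpha_r$ be the simple roots. Split $k=\sum_sk_s$ according to the dyadic sizes $\alpha_j(H)+1/t\asymp1/s_j$, where $H$ is dominant and $1\le s_j\le t$. After reordering, $s$ is a frame, and $\alpha(H)+1/t\asymp1/s_\alpha$ for all $\alpha>0$. Since $M\ne\emptyset$, on the support of $k_s$ we have
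\[\Psi\lesssim\Psi_s:=t^{-d/2}(\min_js_j)^{-1/2}\prod_{\alpha>0}s_\alpha^{m_\alpha/2}.\]
This support has volume $\lesssim v_s:=\prod_js_j^{-1}\prod_{\alpha>0}s_\alpha^{-m_\alpha}$.

Let $T_s$ be convolution with $k_s$ followed by $S_1S_1^*$. Then $\|T_s\|_{1\to\infty}\lesssim t^d\Psi_s$, and \eqref{xi} gives $\|T_s\|_{2\to2}\lesssim t^d\Psi_s^2v_s$. By interpolation,
\[
\|T_s\|_{p'\to p}\lesssim t^{d(\frac12-\frac1p)}(\min_js_j)^{-1/2}
\prod_{\alpha>0}s_\alpha^{m_\alpha(\frac12-\frac1p)}\prod_js_j^{-2/p}.
\]
The logarithm of the last two products is the integral, against $d\tau/\tau$, of the left side of \eqref{clerc} at $L=L_\tau$. These products are therefore at most $(\min_j s_j/\max_j s_j)^{\epsilon}$ for some $0<\epsilon\le\frac12$. Thus
\[\|T_s\|_{p'\to p}\lesssim t^{d(\frac12-\frac1p)}(\max_js_j)^{-\epsilon},\]
and summing over dyadic $s$ completes the proof. \qed

\begin{thebibliography}{BMMP}
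\bibitem[BP]{BP} V. Blomer and A. Pohl, The sup-norm problem on the Siegel modular space of rank two, \emph{Amer. J. Math.} 138 (2016).
\bibitem[BMMP]{BMMP} F. Brumley, S. Marshall, J. Matz and C. Peterson, Quantum ergodicity in the Benjamini--Schramm limit for locally symmetric spaces, arXiv:2604.01075.
\bibitem[Cl]{Cl} J.-L. Clerc, Le comportement \`a l'infini des fonctions de Bessel g\'en\'eralis\'ees, II, \emph{Adv. Math.} 66 (1987).
\bibitem[Da]{Da} J. Dadok, On the $C^\infty$ Chevalley's theorem, \emph{Adv. Math.} 44 (1982).
\bibitem[DKV]{DKV} J. J. Duistermaat, J. A. C. Kolk and V. S. Varadarajan, Functions, flows and oscillatory integrals on flag manifolds and conjugacy classes in real semisimple Lie groups, \emph{Compositio Math.} 49 (1983).
\bibitem[HHH]{HHH} P. Harris, J. Hou and X. Huang, Higher rank spectral projector estimates and a Stein--Tomas restriction theorem, arXiv:2610.29721.
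\bibitem[He]{He} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.
\bibitem[Li]{Li} X. Li, An estimate for spherical functions on $\mathrm{SL}(3,\R)$, 2025.
\bibitem[LZ]{LZ} X. Li and Y. Zhang, Rootwise estimates for Weyl alternants, arXiv:2609.32214.
\bibitem[Ma]{Ma} S. Marshall, $L^p$ norms of higher rank eigenfunctions and bounds for spherical functions, \emph{J. Eur. Math. Soc.} 18 (2016); arXiv:1106.0534.
\bibitem[MT]{MT} J. Matz and N. Templier, Sato--Tate equidistribution for families of Hecke--Maass forms on $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$, \emph{Algebra Number Theory} 15 (2021).
\bibitem[Mo]{Mo} G. Mockenhaupt, A restriction theorem for the Fourier transform, \emph{Bull. Amer. Math. Soc.} 25 (1991).
\bibitem[Ry]{Ry} V. S. Rychkov, On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains, \emph{J. London Math. Soc.} 60 (1999).
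\bibitem[Sa]{Sa} P. Sarnak, Letter to Morawetz, 2004.
\bibitem[So]{So} C. D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, \emph{J. Funct. Anal.} 77 (1988).
\bibitem[St]{St} E. M. Stein, Interpolation of linear operators, \emph{Trans. Amer. Math. Soc.} 83 (1956).
\bibitem[Ta]{Ta} M. Tacy, $L^p$ estimates for joint quasimodes of semiclassical pseudodifferential operators, \emph{Israel J. Math.} 232 (2019), 401--425.
\bibitem[Z1]{Z1} Y. Zhang, On Fourier restriction type problems on compact Lie groups, arXiv:2005.11451.
\bibitem[Z2]{Z2} Y. Zhang, Bounds of restriction of characters to submanifolds, arXiv:2402.03178.
\end{thebibliography}
\end{document}
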